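\documentclass{article}
\usepackage[margin=0.9in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=(\roman*),topsep=0pt,itemsep=0pt}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newcommand{\mc}{\mathcal}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\pl}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ups}{\Upsilon}

\title{The existence of designs of polynomial order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The divisibility conditions for a Steiner system with parameters $(n,q,r)$ are shown to be
sufficient once $n\ge q^{r^C}$, where $C$ is an absolute constant.
For fixed $r$ this bound is polynomial in the block size.
\end{abstract}

\section{Introduction}

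A Steiner system with parameters $(n,q,r)$ is a partition of the edges of the complete
$r$-graph $K^r_n$ into copies of $K^r_q$. For one to exist, $\binom{q-i}{r-i}$ must divide
$\binom{n-i}{r-i}$ for all $i<r$. These conditions are also sufficient beyond some threshold
$n_0(q,r)$, as was proved by Wilson \cite{W1} for $r=2$ and by Keevash \cite{K1} in general;
further proofs appear in \cite{GKLO,DP,K2}. Our concern is the size of the threshold.
Chang \cite{C} made Wilson's theorem explicit. The best general bound known to us is that of
Keevash \cite{K2}, namely
\[ n_0=(4q)^{90q(2q)^r(6k)^2},\qquad\text{where } k=\tbinom qr , \]
which is more than exponential in $q$ already for $r=2$. He asks whether $\log n_0=O(k)$ is
possible, and points to this as a natural limit for probabilistic constructions.
We show that $n_0$ is polynomial in $q$ for each fixed $r$.

Our result applies to all nearly complete hosts. We regard an $r$-graph as a set of edges, or as
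a $\{0,1\}$-valued vector. A vector $J\in\Z^{K^r_n}$ is \emph{$K^r_q$-divisible} if
$\binom{q-|f|}{r-|f|}$ divides $\sum_{e\supseteq f}J_e$ for every vertex set $f$ with $|f|<r$.
A \emph{$K^r_q$-decomposition} of an $r$-graph is a partition of it into copies of $K^r_q$.

\begin{theo}\label{main}
There is an absolute constant $C\in\mathbb N$ for which the following holds.
Let $q>r\ge2$ and $n\ge n_0:=q^{r^C}$. If $G\sub K^r_n$ is $K^r_q$-divisible and each
$(r-1)$-set lies in at most $n/n_0$ edges of $K^r_n\sm G$, then $G$ has a $K^r_q$-decomposition.
In particular, a Steiner system with parameters $(n,q,r)$ exists for every $n\ge q^{r^C}$
that satisfies the divisibility conditions.
\end{theo}

This answers Keevash's question whenever $q-r>C$. When $q-r\le C$ it reduces $\log n_0$ from
superexponential to polynomial in $r$, but leaves the question open; see Section \ref{sec:quant}.

A random $r$-graph of density $1/2$ on fewer than $2^{k/q}$ vertices is unlikely to contain even
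one $K^r_q$, so we have to do without the nibble and without a random reserve.
Instead we pack absorbers algebraically, until they cover nearly the whole host.
Section \ref{sec:pf} deduces the theorem from four lemmas. The algebraic tool is in
Section \ref{sec:label}. It is a form of the block spreading of Wilson and Blanchard
(see \cite{B}), made efficient by a trace construction and by the randomising polynomials of
Ishai and Kushilevitz \cite{IK}. The two main new constructions occupy Sections \ref{sec:abs}
and \ref{sec:pack}. Sections \ref{sec:int} and \ref{sec:ex} adapt the octahedra, local decoders
and clique exchanges of \cite{GJ,W2,K1,K2} so that they lose only polynomial factors.

\emph{Parameters.} From now on the parameters of Theorem \ref{main} are called $q_0,r_0$, and
\[ (q,r)=(q_0-j,r_0-j)\ \text{ for some } 0\le j<r_0,\qquad u=q_0+4r_0^2 . \]
A quantity is \emph{tame} if it is at most $q_0^{r_0^{c}}$ for an absolute constant $c$.
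A product of $r_0^{O(1)}$ quantities with a common tame bound is tame.
We write $a\ll b$ to mean that $1/b$ is tame and $1/a$ exceeds a sufficiently large tame
threshold, whose constant depends only on the constant for $1/b$.
We write $O^*(x)$ for a quantity bounded by $x$ times a tame factor that depends only on $q_0,r_0$.

\emph{Notation.} A \emph{clique} is a copy of $K^r_q$, often identified with its vertex set, and
`divisible' and `decomposition' refer to $K^r_q$. For an integer combination $\Phi$ of cliques,
$(\pl\Phi)_e$ is the sum of the coefficients of the cliques containing $e$.
The \emph{blow-up} $F[h]$ of an $r$-graph $F$ has a \emph{fibre} of $h$ vertices for each vertex
of $F$, and a complete $r$-partite \emph{box} $e[h]$ for each $e\in F$. A \emph{lift} of $F$ is a
copy obtained by choosing one vertex from each fibre. Cliques in a blow-up are always required to
have their vertices in distinct fibres (this is automatic unless $r=1$).
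We write $v_F=|V(F)|$ and $(x)_j=x(x-1)\cdots(x-j+1)$.

Besides Azuma's inequality, we use the following standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item If $n\ge q+r$ then $J\in\Z^{K^r_n}$ is divisible if and only if $J=\pl\Phi$ for some
integer combination $\Phi$ of cliques \cite{GJ,W2}.
\item For some $c>0$ and all large $x$ there is a prime in $[x-x^{1-c},x]$ \cite{H}.
\item If $p\ge v_F$ is prime then $F[p]$ is an edge-disjoint union of lifts of $F$.
(Take $V(F)\sub\F_p$ and use the graphs of the polynomials of degree less than $r$.)
\item If events are revealed in turn, and their conditional probabilities given the past always
have sum at most $\mu$, then with probability at least $1-e^{-\mu/3}$ at most $2\mu$ of them occur.
\end{enumerate}

\section{Proof modulo lemmas}\label{sec:pf}

The decomposition is built in five steps.
\begin{enumerate}[label=\arabic*.]
\item Reduce to a multipartite host, using decompositions of lower uniformity.
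\item Cover nearly all of this host by small edge-disjoint absorbers.
\item Express the leave as a sparse integer combination of cliques.
\item Exchange cliques until the edges of the negative cliques lie in distinct absorbers.
\item Cancel each negative clique, using edges released by those absorbers.
\end{enumerate}

Call an $r$-graph $H$ \emph{dense} if $r!|H|\ge(1-r_0^2/u)v_H^r$.
The absorbers will be copies of the $r$-graph $H[h]$ in our first lemma. Here a copy of $R$ in a
box means an image of $R$ under bijections from its parts to the fibres of the box, in any order.

\begin{lemma}[Absorber]\label{abs}
There are a tame integer $h$, the same for all $(q,r)$, a dense $r$-graph $H$ with $v_H$ tame,
and an $r$-partite $r$-graph $R$ with parts of size $h$, such that
\begin{enumerate}
\item $H[h]$ has a decomposition, and so does $H[h]\sm R'$ for any copy $R'$ of $R$ in any box;
\item there is a non-empty set $\mc Q$ of edge-disjoint cliques in $K^r_q[h]$ whose union meets
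every box in a copy of $R$.
\end{enumerate}
\end{lemma}

The second lemma takes the place of the nibble.

\begin{lemma}[Packing]\label{pack}
If $H$ is dense and $1/N\ll\eps,1/v_H$ then there are edge-disjoint copies of $H$ covering all
but at most $\eps\binom Nr$ edges of $K^r_N$.
\end{lemma}

The next three lemmas concern $K:=K^r_N[M]$, with vertex set $X$ of size $n=NM$. We call its $N$
parts \emph{groups}, and call a set \emph{transversal} if it meets each group at most once.
A multiset of subsets of $X$ is \emph{$\theta$-bounded} if each transversal $f$ with $|f|<r$ lies
in at most $\theta n^{r-|f|}$ of its members. When every member meets at least $r$ groups, it is
enough to check this for $|f|=r-1$. For an integer vector we use the absolute values of the entries
as multiplicities. A family $Z$ of subsets of $X$ is \emph{$\delta$-sparse} if for each $f\sub X$
at most $\delta|X|$ vertices $v\notin f$ have $f\cup\{v\}\in Z$.
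A set \emph{avoids} $Z$ if it contains no member of $Z$.

\begin{lemma}[Integral decomposition]\label{int}
If $1/M\ll1/N\ll\theta\ll\theta'$ then every $\theta$-bounded divisible $L\sub K$ equals $\pl\Phi$
for some $\theta'$-bounded integer combination $\Phi$ of cliques of $K$.
\end{lemma}

\begin{lemma}[Exchange]\label{ex}
Suppose $1/M\ll1/N\ll\theta'\ll1/w$. Let $\mc A$ be a family of edge-disjoint subgraphs of $K$,
each with at most $w$ edges. Let $Z^*$ be a $\theta'$-sparse family of sets with sizes in
$[r,r_0+1]$, which includes every edge of $K\sm\bigcup\mc A$ and every transversal $(r+1)$-subset
of $V(\Gamma)$ for $\Gamma\in\mc A$. Suppose $L\sub K$ and $L=\pl\Phi$ for a $\theta'$-bounded
integer combination $\Phi$ of cliques of $K$.
Then $L=\pl\mc P-\pl\mc N$ for some multisets $\mc P,\mc N$ of cliques of $K$ such that
\begin{enumerate}
\item the edges of the cliques in $\mc N$, listed with multiplicity, lie in distinct members of $\mc A$;
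\item the cliques in $\mc N$ avoid $Z^*$, and those in $\mc P$ avoid $Z^*\sm L$.
\end{enumerate}
\end{lemma}

Assuming these four lemmas, we carry out Steps 2 to 5.

\begin{lemma}[Multipartite hosts]\label{multi}
Suppose $1/m\ll1/N\ll\delta\ll1$, where $m$ is prime, and let $M=mh$. Let $Z$ be a $\delta$-sparse
family of sets with sizes in $[r,r_0]$ such that $K\sm Z$ is divisible.
Then $K\sm Z$ has a decomposition whose cliques avoid $Z$.
\end{lemma}

\begin{proof}
We may assume that all members of $Z$ are transversal. Let $w=|H[h]|$ and choose
$\delta\ll\theta\ll\theta'\ll1/w$. View $K$ as $K'[h]$, where $K'=K^r_N[m]$.
Let $Z'$ be the projection of $Z$ to $V(K')$, and let $Z''\supseteq Z$ consist of the transversal
sets that project into $Z'$. Both are $\delta'$-sparse, where $\delta'=h^{r_0}\delta$.

By (F3), $K'$ is an edge-disjoint union of lifts of $K^r_N$, which we call \emph{layers}.
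Randomise the layers by permuting each group of $K'$ uniformly and independently.
In each layer put an independent uniformly random relabelling of the packing from
Lemma \ref{pack}, with $\eps=\delta$. Then delete each copy of $H$ whose vertex set does not avoid $Z'$.

Fix a transversal $(r-1)$-set $f$ of $K'$ and condition on the permutations of its groups.
An edge $e\supseteq f$ is uncovered before the deletions with probability at most $\delta$.
If it is covered, then the other vertices of its copy of $H$ form a uniformly random transversal
extension of $e$. So for $e\notin Z'$ that copy is deleted with probability at most
$2(v_H+1)^{r_0}\delta'$. Hence the number of edges containing $f$ that end up uncovered has mean at
most $\theta Nm/2$. This number changes by at most $2N$ if we make a transposition in one of the
remaining groups or alter the relabelling of one layer. By Azuma's inequality, it exceeds $\theta Nm$
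with probability at most $\exp(-\theta^2m/64N)$. We fix an outcome in which this happens for no $f$.

Let $\mc A$ consist of the blow-ups $H[h]$ of the surviving copies of $H$.
Their vertex sets avoid $Z$, and $L^*:=K\sm\bigcup\mc A$ is $\theta$-bounded.
The leave $L:=L^*\sm Z$ is divisible, as $K\sm Z$ and $H[h]$ are.
Take $\Phi$ from Lemma \ref{int}. Let $Z^*$ consist of $Z''$, $L^*$ and the transversal
$(r+1)$-subsets of the sets $V(\Gamma)$ with $\Gamma\in\mc A$. The last family is $(1/m)$-sparse,
because a transversal $r$-set determines its layer. Thus $Z^*$ is $\theta'$-sparse, and
Lemma \ref{ex} gives $L=\pl\mc P-\pl\mc N$.

The fibres of each $Q\in\mc N$ span a copy of $K^r_q[h]$. By permuting within these fibres we can
place on them a copy $\mc Q_Q$ of $\mc Q$ that includes $Q$. Its cliques avoid $Z$, since $Q$ avoids
$Z''$. By Lemma \ref{ex}(i) we have $\sum_{Q\in\mc N}\pl\mc Q_Q=\sum_{\Gamma\in\mc A}R_\Gamma$,
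where each $R_\Gamma$ is either empty or a copy of $R$ in one box of $\Gamma$. Therefore
\[ K\sm Z=L+\sum_{\Gamma\in\mc A}\Gamma
=\pl\mc P+\sum_{Q\in\mc N}\pl(\mc Q_Q\sm\{Q\})+\sum_{\Gamma\in\mc A}(\Gamma\sm R_\Gamma). \]
Each $\Gamma\sm R_\Gamma$ has a decomposition by Lemma \ref{abs}(i). So the $\{0,1\}$-vector
$K\sm Z$ is a non-negative integer combination of cliques avoiding $Z$, as required.
\end{proof}

For Step 1 we decompose links in increasing order of uniformity, as in the cover down argument of
\cite{GKLO}. The forbidden family $Z$ prevents different links from competing for edges.

\begin{proof}[Proof of Theorem \ref{main}]
In this proof $(q,r)=(q_0,r_0)$ and $n=v_G$. Choose a tame $n_0$ and parameters
$1/n_0\ll1/N_1\ll\beta\ll\delta\ll1$, and suppose $n\ge n_0$. Take a prime
$m\in[n/(2N_1h),n/(N_1h)]$. Partition the vertices into $N\in[N_1,2N_1]$ groups of size $M=mh$
and a remainder of size less than $M$.

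The \emph{core} of a set consists of those of its vertices that lie in the remainder or share a
group with another of its vertices. We process the sets $S$ with $|S|\le r$ that equal their own
core, in non-increasing order of size, finishing with $S=\emptyset$. Let $X_S$ be the union of the
groups disjoint from $S$. At step $S$ we will cover all remaining edges of $G$ that contain $S$,
using cliques $S\cup Q$ with $Q\sub X_S$ transversal. These cliques have core $S$.

For $|T|\le r$, let $\mu(T)$ count the edges of $K^r_n\sm G$ that contain $T$, together with the
cliques chosen so far that contain $T$ and whose core is not contained in $T$.
Call $T$ \emph{full} if $\mu(T)\ge(\beta n)^{r-|T|}$. We maintain
\begin{equation}\label{inv}
\mu(T)\le4(\beta n)^{r-|T|}\quad\text{whenever }|T|<r.
\end{equation}
As $\sum_{v\notin T}\mu(T\cup\{v\})\le q\mu(T)$, it follows that at most $4q\beta n$ of the sets
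$T\cup\{v\}$ are full. At the start of step $S$, let $Z_S$ consist of those $T\sub X_S$ for which either
\begin{itemize}
\item $|T|=r-|S|$ and $T\cup S$ is full, or
\item $|T|>r-|S|$ and $T\cup S'$ is full for some $S'\sub S$.
\end{itemize}
This family is $\delta$-sparse in $X_S$.

An $r$-subset of a potential clique $S\cup Q$ has its core inside $S$, so it contains no previously
processed core. Hence it is full exactly when it is already covered or is not an edge of $G$.
Also, every edge of $G$ whose core strictly contains $S$ is already covered.

Suppose $|S|<r$. By the last paragraph, the link of $S$ in the uncovered part of $G$ is the
complete multipartite $(r-|S|)$-graph on $X_S$ with $Z_S$ removed. Being the link of a divisible
$r$-graph, it is $K^{r-|S|}_{q-|S|}$-divisible. Lemma \ref{multi} decomposes it into cliques $Q$
avoiding $Z_S$, and we choose all the sets $S\cup Q$. If instead $|S|=r$ and $S$ is an uncovered edge
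of $G$, we greedily choose one transversal $(q-r)$-set $Q\sub X_S$ avoiding $Z_S$. This is possible
because each vertex choice excludes at most a proportion $q^r\delta+q/(N-r)$ of $X_S$.
In both cases the new cliques are edge-disjoint and contain no full $r$-set,
so they use only uncovered edges of $G$.

It remains to verify \eqref{inv}. The edges of $K^r_n\sm G$ contribute at most $n^{r-|T|}/n_0$ to
$\mu(T)$. Consider a contributing clique with core $S$. If $|S\cup T|\le r$, then it has an edge
containing $T$ whose core is not contained in $T$. There are at most $rMn^{r-|T|-1}\le rn^{r-|T|}/N$
such edges, and each is covered at most once. If $|S\cup T|>r$, then step $S$ chooses at most one
clique containing $T$, and none if $T$ is already full. These cliques therefore contribute at most
$(\beta n)^{r-|T|}+1$ in total. Adding the three bounds gives \eqref{inv}.
\end{proof}

\section{Labels}\label{sec:label}

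We now explain how to make overlapping subgraphs edge-disjoint by passing to a blow-up.
Each subgraph will label its edges, and will be given those edges of the blow-up whose colour
matches the label. The size of the blow-up depends on how hard the labels are to compute.

A function $\binom Ur\to\F_p$ is \emph{additive} if it has the form $e\mapsto z+\sum_{v\in e}y_v$.
A function on a subset of $\binom Ur$ has \emph{complexity at most $\ell$} if it is given by a
formula in $+$ and $\times$ with at most $\ell$ occurrences of additive functions.
For example, if $p>r$ and $Y\sub U$, then the indicator of any condition on $|e\cap Y|$ is a
polynomial of degree at most $r$ in $|e\cap Y|$, so it has complexity at most $2r+1$.

\begin{lemma}\label{label}
Let $r<|U|\le p$ with $p$ prime, let $\ell,s\ge1$, and put $h'=p^{rs\binom{\ell+1}2}$.
There is a colouring of the edges of $\binom Ur[h']$ by $\F_p^s$ with the following properties.
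\begin{enumerate}
\item Every box, with its fibres in any order, is isomorphic to one coloured model box that depends
only on $p,r,\ell,s$. All colours are equally frequent in the model box.
\item Let $F\sub\binom Ur$, and let $c:F\to\F_p^s$ have coordinates of complexity at most $\ell$.
Then the $r$-graph consisting of the edges of colour $c(e)$ in $e[h']$, for all $e\in F$,
is an edge-disjoint union of lifts of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with a colouring that handles one additive function. Regard $U$ as a subset of $\F_p$ and
put $\alpha_v=(1,v,\dots,v^{r-1})$, so that $(\alpha_v:v\in e)$ is a basis of $\F_p^r$ for every
$r$-set $e$. Take $\F_p^r$ as the fibre. An edge $(x_v:v\in e)$ of the box over $e$ determines a
linear map $\Lambda$ by $\Lambda\alpha_v=x_v$, and we colour it by the trace of $\Lambda$.
In terms of the dual basis this is $\sum_{v\in e}\alpha_v^*(x_v)$. After a linear change in each
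fibre, it is the sum of the first coordinates of the $x_v$, which gives (i).

Given $c(e)=z+\sum_{v\in e}y_v$, take for each linear map $\Lambda_0$ of trace $z$ the lift
\[ x_v=\Lambda_0\alpha_v+y_v\alpha_v . \]
Over $e$, the map $\Lambda-\Lambda_0$ is diagonal in the basis $(\alpha_v:v\in e)$, with entries
$y_v$. So $\Lambda$ runs exactly once through the maps of trace $c(e)$, which gives (ii).

By taking products of fibres, colours and lifts, we can handle any vector of additive functions.
For the same reason it suffices to prove the lemma for $s=1$.

Let $\mc M$ be the set of $\ell\times\ell$ matrices over $\F_p$ with $-1$ on the subdiagonal and
$0$ below it. There are $\binom{\ell+1}2$ free entries, so the product construction assigns a member
of $\mc M$ to each edge of $\binom Ur[h']$. We define the colour of the edge to be its determinant.

Following \cite{IK}, let $\mc U$ be the group of pairs $(P,P')$ of upper unitriangular matrices in
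which $P'$ agrees with the identity outside its last column. It acts on $\mc M$ by
$A\mapsto PAP'^{-1}$, preserving the determinant. Using the subdiagonal entries as pivots, row
operations clear all free entries outside the last column. Column operations then clear the last
column apart from its top entry, which equals $\det A$. So the orbits are the $p$ level sets of
$\det$. Since $|\mc U|=p^{\binom\ell2+\ell-1}=|\mc M|/p$, they all have size $|\mc U|$ and the
action is free. In particular (i) holds.

Next we express $c$ as a determinant, in the manner of \cite{V}. Reading sums as parallel
connections and products as series connections, we obtain an acyclic network on $\{0,\dots,\ell\}$,
with increasing arcs and additive weights, such that $c$ is the sum over paths from $0$ to $\ell$ of
the product of the weights. For $i\le j$ let $A(e)_{ij}$ be the total weight of the arcs from $i-1$
to $j$. This defines $A(e)\in\mc M$. Its leading principal minors satisfy
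$d_j=\sum_{i\le j}d_{i-1}A(e)_{ij}$, so $\det A(e)=c(e)$.

For fixed $(P,P')\in\mc U$ the entries of $PA(e)P'^{-1}$ are additive in $e$, so the edges assigned
these matrices split into lifts of $F$. As $(P,P')$ varies, $PA(e)P'^{-1}$ runs exactly once through
the members of $\mc M$ with determinant $c(e)$. This proves (ii).
\end{proof}

\section{The absorber}\label{sec:abs}

A clique of $K^r_u$ is specified by the $t:=u-q\le5r_0^2$ vertices that it omits.
This short description will let us number the cliques through an edge by a formula of low complexity.

\subsection{Weights}

Fix $g\in K^r_u$. For $0\le j\le r$, a \emph{$j$-sequence} is a sequence $(w_1,\dots,w_t)$ of
distinct elements of $[u]$, of which the first $j$ are in $g$ and the others are not.
It represents the clique $[u]\sm\{w_1,\dots,w_t\}$. If $|g\sm e|=i$, then the number of
$j$-sequences whose clique contains the edge $e$ is
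\[ b_{ij}=(i)_j\,(u-r-i)_{t-j}. \]
The matrix $(b_{ij})_{0\le i,j\le r}$ is triangular with positive diagonal, so its determinant $D$
is a tame positive integer. By Cramer's rule there are integers $\nu_j$, of tame absolute value,
with $\sum_jb_{ij}\nu_j=D\cdot1_{i=0}$. Giving weight $\nu_j$ to each $j$-sequence produces a
\emph{local decoder} (compare \cite{W2,K2}), that is, an integer combination $\Psi$ of cliques of
$K^r_u$ with
\begin{equation}\label{dec}
\pl\Psi=D\cdot1_g\qquad\text{and}\qquad\textstyle\sum_Q|\Psi_Q|=O^*(1).
\end{equation}
Also, Vandermonde's identity gives $\sum_j\binom tjb_{ij}=(u-r)_t=:\kappa$ for every $i$.
Take a tame prime $p\ge u\kappa(1+\max_j|\nu_j|)$, and put $a=\lfloor p/\kappa\rfloor$ and
$\lambda=a\kappa$, so that $(1-1/u)p\le\lambda\le p$.

Let $\mc B$ consist of $a\binom tj$ copies of each $j$-sequence, for every $j$. Define $\mc B_g$ in
the same way, with $a\binom tj-\nu_j\ge0$ copies. The cliques of $\mc B$ cover every edge $\lambda$
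times. So do those of $\mc B_g$, except that $g$ is covered $\lambda-D$ times.

\subsection{Construction}

\begin{proof}[Proof of Lemma \ref{abs}]
We first label the cliques of $\mc B$, and likewise those of $\mc B_g$. For a $j$-sequence $w$
disjoint from $e$, let $d_b(e)$ count the elements $x<w_b$ that lie in the same part of
$\{g,[u]\sm g\}$ as $w_b$ and are outside $e\cup\{w_1,\dots,w_{b-1}\}$.
For fixed $w$ this is additive in $e$. For fixed $e$ and $j$, the map $w\mapsto(d_1(e),\dots,d_t(e))$
is a bijection onto a product of intervals that depend only on $j$ and $i=|g\sm e|$.

Number the cliques through $e$ by $0,1,2,\dots$, ordering them lexicographically by $j$, then by
copy number, then by $(d_1(e),\dots,d_t(e))$. For a given clique and a given $i$, its number is an
integer affine function of the $d_b(e)$. Multiplying by the indicator of $|g\sm e|=i$ and summing
over $i$, we see that each clique has a labelling of complexity at most $\ell:=2(r+1)^2$.

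Apply Lemma \ref{label} with $U=[u]$ and $s=1$, and let $H$ consist of the edges with colours in
$[0,\lambda)$. Then $v_H$ is tame, and $H$ is dense as $r!|H|/v_H^r=(u)_ru^{-r}\lambda/p$.
The labelled cliques of $\mc B$ give a $K^r_q$-decomposition $\mc D$ of $H$.
The constant labellings $0,\dots,\lambda-1$ of $K^r_u$ give a $K^r_u$-decomposition $\mc D'$ of $H$.

Apply Lemma \ref{label} again, with $U=V(H)$, the same $\ell$ and $s$, and a prime $p'\in[v_H,2v_H]$,
noting that $p'\ge\lambda$. Let $h$ be the resulting fibre size. Let $R$ consist of the edges of the
model box with colours in $[\lambda-D,\lambda)$. Put a copy of the labelled family $\mc B$ on each
member of $\mc D'$, and take each clique of $\mc D$ with each constant label in $[\lambda,p')$.
Every edge of $H$ receives every label exactly once, so $H[h]$ has a decomposition.

Given $g\in H$, use $\mc B_g$ instead of $\mc B$ on the member of $\mc D'$ containing $g$.
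The only change is that $g$ loses the labels in $[\lambda-D,\lambda)$.
We thus decompose $H[h]$ minus a copy of $R$ in $g[h]$. By Lemma \ref{label}(i), permuting within
fibres turns this copy into any other in $g[h]$. This proves (i). For (ii), apply Lemma \ref{label}
to $K^r_q$ with the same $p',\ell,s$, and lift the $D$ constant labellings from $[\lambda-D,\lambda)$.

So far $h$ depends on $(q,r)$, but it is always a power of a prime exceeding $q_0$. By (F3),
properties (i) and (ii) persist when we multiply $h$ by such a prime and blow up $R$ accordingly.
We may therefore replace $h$ by the product of its $r_0$ values, which is tame.
\end{proof}

\section{Approximate decomposition}\label{sec:pack}

In this section we prove Lemma \ref{pack}. Polynomial interpolation gives copies of $H$ in which
an $r$-set plays the role of each ordered edge of $H$ at most once. We would like to label the
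$r$-set by that role, but doing so efficiently requires an order on its vertices. When $q_0$ is small
in terms of $r_0$, a short formula can sort the vertices. Otherwise we obtain an order from a rainbow
colouring in a small proportion of cases, and match up all other cases by inclusion-exclusion.

\subsection{Preparations}

Write $V=V(H)$. Let $\Theta\sub V^r$ be the set of orderings of edges of $H$, and write
$|\Theta|=(1-\eta)|V|^r$, so that $\eta\le r_0^2/u$. Fix $\xi\ll\eps$ with $1/\xi$ tame.
We write $x\approx y$ for $x=(1+O((2r)^r\xi))y$. Since
$(u/r_0^2)^{r_0+1}\ge4^{r_0}q_0/r_0^2\ge q_0$, there is a positive integer $d=r_0^{O(1)}$ with
$\eta^d\le\xi$.

\emph{Codes.} If $|Y|\ge r$ and $1/|B|\ll\xi,1/|Y|$, then by (F2) and (F3) there is a family
$\mc F(Y,B)$ of at least $(1-\xi)|B|^r$ maps $Y\to B$, each determined by its values at any $r$ points.
Fix a set $U$ of tame size with $1/|U|\ll\xi,1/|V|$. For each non-empty $S\sub[r]$, take
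$\mc F(V,U\times S)$ and permute the values independently at random at each point of $V$.
Each member becomes a uniformly random map. So for some outcome there is a subfamily $\mc F_S$ of
maps $(\phi,\tau):V\to U\times S$ with $\phi$ injective and $|\mc F_S|\approx|U|^r|S|^r$.

\emph{Slots.} Fix a tame prime $p$ with $1/p\ll1/|U|,|V|^{-d}$. Let $b$ be the largest multiple of
$r!$ with $|V|^db\le p$. We regard $A:=V^d\times[b]$ as a subset of $\F_p$, and note that
$|A|^r\approx p^r$. A point of $A^r$ can be written as $(y^1,\dots,y^d,z)$ with $y^j\in V^r$ and
$z\in[b]^r$. Its \emph{level} is the least $j$ with $y^j\in\Theta$, if there is one.
The level is unchanged by reordering the $r$ elements of $A$.
A \emph{slot} of level $j$ is obtained from a point of level $j$ by letting $y^j$ range over $\Theta$
and fixing everything else. The slots partition all but a proportion $\eta^d$ of $A^r$.
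Each slot has the form
\[ \pi=\{(\pi_1(y_1),\dots,\pi_r(y_r)):(y_1,\dots,y_r)\in\Theta\} \]
for some injections $\pi_i:V\to A$.

\emph{The goal.} For $s=r$ or $s=r+1$, we will construct a family of copies of $H$ in $U$, with
edges labelled by $\F_p^s$, such that
\begin{enumerate}[label=(\alph*)]
\item each coordinate of each labelling has complexity $r_0^{O(1)}$;
\item no $r$-set receives the same label from two members of the family;
\item the number of members, multiplied by $|H|$, is $\approx p^s|U|^r/r!$.
\end{enumerate}
This suffices. Indeed, Lemma \ref{label} then gives edge-disjoint copies of $H$ on a tame number
$N'=|U|h'$ of vertices, covering $\approx N'^r/r!$ edges. If $1/N\ll1/N'$, then by (F2) there is a
prime $m\ge|V|$ with $(1-\xi)N\le mN'\le N$. Blowing up by $m$ and using (F3), we cover
$\approx N^r/r!$ edges of $K^r_N$.

\subsection{Small blocks}

Suppose $q_0<(2r_0)^{2r_0}$, so that $\log|U|=r_0^{O(1)}$. A random map $U\to[r^2]$ is injective on
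a given $r$-set with probability at least $1/2$. Hence there is a list of $r_0^{O(1)}$ maps
$\tau_1,\tau_2,\ldots:U\to[r^2]$ such that on each $r$-set $e$ at least one is injective.
Write $e=\{v_1,\dots,v_r\}$ in increasing order of the first such map.

For each injection $\phi$ from $\mc F_{\{1\}}$ and each slot $\pi$, take the copy $\phi(H)$ and give
its edge $e$ the label $(\pi_i(\phi^{-1}v_i))_{i\in[r]}$. Together with $e$, the label determines
$\pi$ and $\phi^{-1}|_e$, and hence $\phi$. This gives (b). There are $\approx p^r/|\Theta|$ slots,
which gives (c). The $i$th coordinate of the label is
\[ \sum_j\sum_{c\in[r^2]}I_{ijc}(e)\sum_{v\in e:\ \tau_j(v)=c}\pi_i(\phi^{-1}v), \]
where $I_{ijc}(e)$ indicates that $\tau_j$ is the first map injective on $e$ and that exactly $i$
vertices $v\in e$ have $\tau_j(v)\le c$. The inner sum is additive, and injectivity of $\tau_j$ on
$e$ is the conjunction of the $r^2$ conditions $|e\cap\tau_j^{-1}(c)|\le1$. This gives (a).

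\subsection{Large blocks}

Now suppose $q_0\ge(2r_0)^{2r_0}$. Call a non-empty set $S\sub[r]$ \emph{even} or \emph{odd}
according to the parity of $r-|S|$. Let $\sigma_0$ and $\sigma_1$ be the sums of $|S|^r$ over the
even and the odd sets respectively. Counting surjections $[r]\to[r]$ gives $\sigma_0-\sigma_1=r!$.
Also $\eta\le(2r_0)^{-r_0}\le1/\sigma_0$, so $\sigma_1\le(1-\eta)\sigma_0$. Put
\[ t=\Big\lfloor\frac{p}{(1-\eta)\sigma_0}\Big\rfloor,\qquad a=|A|/|V| . \]
As $t\sigma_1\le p$, we can choose disjoint sets $P_S\sub\F_p$ of size $t|S|^r$ for the odd sets $S$.
Let $P$ be their union. For each odd $S$, identify $A$ with $V\times S\times[a/|S|]$ by a bijection
that preserves the first coordinate.

Call a slot \emph{increasing} if its component $z\in[b]^r$ is strictly increasing.
There are at least $(1-2\xi)a^r/(r!(1-\eta))$ increasing slots, and at most $a^r/r!$ of them have
level $1$. Consider the pairs $(\pi,\rho)$ of an increasing slot $\pi$ and an element $\rho\in\F_p$,
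excluding those in which $\pi$ has level $1$ and $\rho\in P$. Their number is at least
\[ \big((1-2\xi)\sigma_0-\sigma_1\big)\,ta^r/r!\ \ge\ (1-2\xi\sigma_0)\,ta^r . \]
Let $\mc T$ be a set of $\lceil(1-2\xi\sigma_0)ta^r\rceil$ such pairs. For each odd $S$ fix an injection
\[ \iota_S:\mc T\to\mc F(U,[a/|S|])\times P_S , \]
which is possible because the target has size at least $(1-\xi)ta^r$.

Our family has one member $\phi(H)$ for each even $S$, each $(\phi,\tau)\in\mc F_S$ and each
$\omega\in\mc T$. So (c) holds with $s=r+1$, since
$\sigma_0|U|^r\cdot ta^r\cdot(1-\eta)|V|^r\approx p^{r+1}|U|^r$.
To label an edge $e=\phi(g)$, where $g\in H$, we define $x:e\to A$ and $\rho\in\F_p$ as follows.
\begin{enumerate}[label=\arabic*.]
\item If $\tau(g)=[r]$, write $\omega=(\pi,\rho)$ and let $x(\phi y)=\pi_{\tau(y)}(y)$ for $y\in g$.
\item Otherwise let $c=\min([r]\sm\tau(g))$ and $S'=S\triangle\{c\}$, which is an odd set containing
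$\tau(g)$. Write $\iota_{S'}(\omega)=(\psi,\rho)$, and for $y\in g$ let
\[ x(\phi y)=(y,\tau(y),\psi(\phi y))\in V\times S'\times[a/|S'|]=A. \]
\end{enumerate}
The label is $\big(\sum_{v\in e}x(v)\alpha_v,\ \rho\big)\in\F_p^{r+1}$, with $\alpha_v$ as in the
proof of Lemma \ref{label}.

For a fixed member of the family, the label is additive in $e$ under rule 1, and also under rule 2
for each fixed $c$. The indicator of each of these $r+1$ cases is a product of at most $r$ conditions
on the counts $|e\cap\phi(\tau^{-1}(i))|$. Thus the complexity is $O(r^3)$, and (a) holds.

For (b), suppose that we know $e$ and its label. We then know $\rho$, and also $x$, because
$(\alpha_v:v\in e)$ is a basis. Rule 2 was used exactly when $x$ has level $1$ and $\rho\in P$.
In that case $\rho$ determines $S'$, and then $x$ determines $g$, $(\phi,\tau)|_g$ and $\psi|_e$.
From these we recover in turn $c$, $S$, $(\phi,\tau)$, $\psi$ and $\omega$.
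If rule 1 was used then $S=[r]$. Sorting the values of $x$ by their coordinate in $[b]$ recovers
$\tau\phi^{-1}|_e$ and produces a point of the slot $\pi$. This point determines $\pi$ and
$\phi^{-1}|_e$, so again we recover $\omega$ and $(\phi,\tau)$.
This proves (b), and with it Lemma \ref{pack}. \qed

\section{Integral decomposition}\label{sec:int}

We return to $K=K^r_N[M]$, with $n=NM$.

\subsection{Random extensions}

The following lemma controls all random choices in this section and the next.
Here `whp' means with failure probability at most $rn^re^{-\sqrt n/3}$.
As $n$ exceeds a large tame threshold, we can take a union bound over $O(n^r)$ such events.

\begin{lemma}\label{spread}
Let $W_1,W_2,\dots$ be a $\theta$-bounded sequence of sets, where $\theta\ge n^{-1/2}$.
Let $a\ge1$, and let $Y_1,Y_2,\dots$ be random sets, revealed in turn, such that
$\mathbb P(T\sub Y_i\mid\text{past})\le(a/n)^{|T|}$ for all $T$ and $i$. Put $\theta^+=2(2a)^r\theta$.
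\begin{enumerate}
\item Whp the sequence $(W_i\cup Y_i)$ is $\theta^+$-bounded.
\item Given $E\sub K$ with $|E|\le wn$ and $w\ge1$, whp at most $\theta^+wn$ of the sets $W_i\cup Y_i$
contain an edge of $E$ that is not contained in $W_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ be transversal with $|g|\le r$. Consider the events that $g\sub W_i\cup Y_i$ and
$|g\cap W_i|<r$. Grouping them by $f=g\cap W_i$, we see that their conditional probabilities have sum
at most $\sum_f\theta n^{r-|f|}(a/n)^{|g|-|f|}\le(2a)^r\theta n^{r-|g|}$.
Both statements follow from (F4), after summing over $g\in E$ in the case of (ii).
\end{proof}

The hypothesis on $Y_i$ holds if it consists of at most $a/2$ independent uniform vertices,
conditioned on an event of probability at least $1/2$. In particular it holds with $a=2u$ when we
extend $W_i$ by at most $u$ random vertices in distinct new groups, provided that $|W_i|\le2u$.

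\subsection{Octahedra}

Identify each group with $\{0,\dots,M-1\}$. The \emph{type} of a transversal set is the set of groups
that it meets. We encode a transversal set $f$ of type $S$ by the monomial $z^f=\prod_{i\in S}z_i^{f_i}$.
An \emph{octahedron} of type $S$ is a signed sum $O=\prod_{i\in S}(z_i^{x_i}-z_i^{x'_i})$, with
$x_i\ne x_i'$, of $2^{|S|}$ transversal sets, called its \emph{corners}.
Boundedness of a family of octahedra refers to their vertex sets.
If $Y$ is a transversal set of $q-|S|$ vertices in other groups, then $O*Y$ denotes the signed sum of
cliques obtained by adding $Y$ to each corner. A set that misses some group in $S$ lies in equally
many positive and negative cliques of $O*Y$. In particular, $\pl(O*Y)=O$ when $|S|=r$.

\begin{proof}[Proof of Lemma \ref{int}]
Choose $\theta\ll\gamma\ll\theta'$. We first find an $O^*(\gamma)$-bounded family of cliques whose
integer span contains $L$, paying no attention to the size of the coefficients.

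\emph{Removing the marginals.} For $J\in\Z^K$, let $J_{f,I}$ be the sum of $J_e$ over the edges
$e\supseteq f$ of type $I$. Starting from $J=L$, for $i=0,\dots,r-1$ we subtract cliques so as to make
$J_{f,I}=0$ whenever $|f|\le i$. Suppose that this holds for $|f|<i$, and fix $S\sub[N]$ with $|S|=i$.

Let $\Lambda_S$ be the lattice of $K^{r-i}_{q-i}$-divisible vectors on $E_S:=\binom{[N]\sm S}{r-i}$.
By (F1) it is generated by the $(q-i)$-cliques on $[N]\sm S$, and in fact a tame family $\mc B_S$ of
these suffices. Indeed, by \eqref{dec} a tame family generates a lattice containing $D'\Z^{E_S}$ for
some tame $D'$. Each further clique outside the current span at least halves the index, so at most
$N^r\log_2D'$ more are needed.

For $f$ of type $S$, the vector $J_f:=(J_{f,I})_{I\supseteq S}$ lies in $\Lambda_S$, because its
degrees are sums of degrees of the divisible vector $J$. The polynomial $\sum_fJ_fz^f$ vanishes when
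any one variable is set to $1$. It is therefore a combination, with coefficients in $\Lambda_S$, of the
octahedra $O=z^x\prod_{j\in S}(z_j-1)$ with $x\in\{0,\dots,M-2\}^S$.
Write the coefficient of $O$ as $\sum_{B\in\mc B_S}c_{O,B}\,\pl B$ with $c_{O,B}\in\Z$.
Choose independent uniformly random transversal sets $Y_{O,B}$ of type $B$, and subtract
$\sum_{O,B}c_{O,B}\,\pl(O*Y_{O,B})$ from $J$. This makes $J_f=0$ for all $f$ of type $S$,
and changes no other $J_{f,I}$ with $|f|\le i$. We do this for every $S$.

Over the whole procedure, a transversal set $f$ lies in the vertex set of $O$ for at most a tame
multiple of $n^{r-1-|f|}$ pairs $(O,B)$. These vertex sets thus form an $n^{-1/2}$-bounded multiset.
By Lemma \ref{spread} with $a=N$, we may assume that the cliques used are $\theta$-bounded.
The resulting $J$ then has $O^*(\theta)$-bounded support.

\emph{Long division.} Fix $I\in\binom{[N]}r$ and regard the part of $J$ of type $I$ as a polynomial
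$J^I$. Put $\Delta_d=\prod_{i\in I}(z_i^d-1)$. As all marginals vanish, $\Delta_1$ divides $J^I$.
Let $d=\lceil\gamma M\rceil$, and work with Laurent polynomials. While there is a monomial $z^x$ with
$\sum_ix_i\ge rd$, cancel one of greatest degree by a multiple of $z^{x-(d,\dots,d)}\Delta_d$.
Every monomial that arises has non-negative degree, so its exponent has the form $y-d\mathbf j$
with $y$ in the support of $J^I$ and $\mathbf j\in(\Z\cap[0,r/\gamma])^I$.
We end with a remainder supported in the convex set
\[ \Sigma=\Big\{x:\ 0\le\sum_ix_i<rd,\quad -rM<x_i<M\text{ for all }i\Big\}. \]
Since $\Delta_1$ divides $\Delta_d$, it divides the remainder, so $J^I=P\Delta_d+P'\Delta_1$ for
some integer Laurent polynomials $P,P'$. The Newton polytope of a product is the sum of the Newton
polytopes of its factors. Hence $z^x\Delta_1$ is supported in $\Sigma$ for each monomial $z^x$ of $P'$.

Reducing exponents modulo $M$, and summing over $I$, we express $J$ as an integer combination of
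\emph{long} octahedra $z^x\Delta_d$ and \emph{short} octahedra $z^x\Delta_1$.
Fix a transversal $(r-1)$-set $f$. By the form of the exponents, at most $(r/\gamma+1)^rO^*(\theta)n$
edges containing $f$ are corners of the long octahedra used. By the definition of $\Sigma$, at most
$N(r+1)^{r-1}rd$ such edges are corners of the short ones. Each edge is a corner of at most $2^r$
octahedra of each kind. So the octahedra used are $O^*(\gamma)$-bounded.
Write each as $\pl(O*Y)$ for a random extension $Y$. By Lemma \ref{spread}, we obtain $L=\pl\Phi_0$
with $\Phi_0$ supported on an $O^*(\gamma)$-bounded set $\mc G$ of cliques.

\emph{Reducing the coefficients.} We finish with local decoders, as in \cite{K2}.
Let $\Phi_1$ be the reduction of $\Phi_0$ modulo $D$, with entries in $[0,D)$.
Then $L-\pl\Phi_1=DJ'$ for an integer vector $J'$ with $|J'_e|\le L_e+(\pl\mc G)_e$.
So $\Phi_1$ and $J'$ are $O^*(\gamma)$-bounded. Extend each of the $|J'_e|$ signed copies of each edge
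$e$ to a random transversal $u$-set, and put on it the correspondingly signed decoder \eqref{dec}
for $e$. Adding these decoders to $\Phi_1$ gives $\Phi$ with $\pl\Phi=L$.
By Lemma \ref{spread}, whp $\Phi$ is $O^*(\gamma)$-bounded, and so $\theta'$-bounded.
\end{proof}

\section{Clique exchange}\label{sec:ex}

We use versions of the splitting and elimination operations of \cite{K1,K2} (see also \cite{DKP}).
One round of each is enough here, since the combination $\Phi$ is known in advance.

Take a prime $p\in[q,2q]$ and let $\Omega=K^r_q[p]$. The polynomials of degree less than $r$ give a
decomposition $\Ups^+$ of $\Omega$, and the monic polynomials of degree $r$ give another, $\Ups^-$.
Two distinct cliques of $\Ups^+\cup\Ups^-$ share at most $r$ vertices.

To \emph{split} a signed clique $\pm Q$, extend it by new vertices to a copy of $\Omega$ with
$Q\in\Ups^+$, and replace it by $\pm(\Ups^--(\Ups^+\sm\{Q\}))$. This preserves $\pl$.
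Each edge $e$ of $Q$ now lies in just one of the replacing cliques, its \emph{near} clique, which has
the original sign and meets $Q$ exactly in $e$. Every other edge of $\Omega$ occurs once with each sign.

To \emph{eliminate} a pair $Q^+-Q^-$ of cliques meeting exactly in an edge $e$, first extend $e$ by new
vertices to a clique $Q'$. Then split $+Q^+$ and $-Q^-$, using copies of $\Omega$ that meet exactly in
$Q'$ and both have $Q'$ as the near clique of $e$. The two occurrences of $Q'$ cancel.
In the result $e$ does not occur, each other edge of $Q^\pm$ occurs once with its original sign,
and each new edge occurs once with each sign.

\begin{proof}[Proof of Lemma \ref{ex}]
Regard $\Phi$ as a list of signed cliques. For each edge $e$, pair its negative occurrences with
distinct positive occurrences. One positive occurrence is left over if $e\in L$, and none otherwise.
Call two cliques \emph{partners} if they contain paired occurrences; each clique has at most $q^r$ partners.

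In the first round we split every clique of the list. In the second round, for each pair of
occurrences, we eliminate their two near cliques. Each operation has one or two \emph{root} cliques,
with union $W$, and a set $Y$ of new vertices, where $|W\cup Y|\le a:=6q^2$. Each clique that it produces
lies in the union of $Y$ and one root. Its \emph{new edges} are those edges of these cliques that
meet $Y$. A member of $\mc A$ is \emph{hit} once it contains a new edge.
We perform the operations one at a time, choosing the new vertices uniformly subject to the following rules.
\begin{enumerate}[label=\arabic*.]
\item $W\cup Y$ is transversal. In the first round, $Y$ also misses the groups of the new vertices
already chosen for partners.
\item No subset of $W\cup Y$ that meets $Y$ belongs to $Z^*$.
\item No new edge lies in a member of $\mc A$ that has already been hit.
\end{enumerate}
Rule 1 for the first round ensures that in the second round the two roots meet exactly in an edge and
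have transversal union. If ever fewer than half of the $n^{|Y|}$ sequences of vertices are valid
choices, we abort and take $Y=\emptyset$ from then on.

Lemma \ref{spread} applies to the first round, with $2a$ in place of $a$. By its part (i), we may assume
that the near cliques are $O^*(\theta')$-bounded. It then applies to the second round, once for the
positive roots and once for the negative roots. For each transversal $(r-1)$-set $f$, apply its part (ii)
to the union of the at most $n$ members of $\mc A$ that have an edge containing $f$.
An operation hits at most $a^r$ members, so we may assume that only $O^*(\theta'w)n$ of these are ever
hit. The union of the hit members is therefore $O^*(\theta'w^2)$-sparse throughout. It follows that a
uniformly random sequence of vertices fails to be a valid choice with probability
$O^*(1/N+\theta'w^2)<1/2$. Hence there is an outcome in which we never abort.

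Let $\mc P$ and $\mc N$ be the positive and negative cliques at the end, so that $L=\pl\mc P-\pl\mc N$.
Every new edge lies in a member of $\mc A$, by rule 2. New edges from different operations lie in
different members, by rule 3. So do two new edges from the same operation, since otherwise their union
would contain an $(r+1)$-set violating rule 2. Every original negative occurrence of an edge has been
eliminated, and each new edge occurs negatively exactly once. This proves (i).

Finally, let $T$ be a subset of a final clique with $|T|\ge r$. If the clique is from the second round,
then either $T$ meets the new vertices of that operation, or $T$ is a subset of a near clique other than
its eliminated edge, and so meets the new vertices of a splitting. Either way $T\notin Z^*$ by rule 2.
If the clique is from the first round, then $T\notin Z^*$ unless the clique is near and $T$ is its
original edge. A near clique survives only for an unpaired occurrence, in which case it is positive
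and $T\in L$. This proves (ii).
\end{proof}

\section{Quantitative considerations}\label{sec:quant}

Every $n\equiv q\pmod{(q)_r}$ satisfies the divisibility conditions, so for fixed $r\ge2$
Theorem \ref{main} gives Steiner systems with $q<n\le q^{O_r(1)}$ for every $q>r$.
In the other direction, Fisher's inequality for the link of $r-2$ points shows that any Steiner system
with $n>q$ has $n>(q-r+1)^2$. The least order of a non-trivial Steiner system is thus $q^{\Theta_r(1)}$.
The theorem also shows that any partial Steiner system on $v$ points extends to a Steiner system of each
order $n\ge vq^{r^C}$ that satisfies the divisibility conditions.

To compare with the question of \cite{K2}, suppose that $q-r>C$. If $r>C$ then
$k\ge\binom q{C+1}=\Omega(q^{C+1})$, and if $r\le C$ then $k\ge q$. In both cases
$\log n_0=r^C\log q=O(k)$. We have not proved this estimate for $q-r\le C$; for $q=r+1$ it would say
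that $n_0\le2^{O(r)}$. We have made no attempt to optimise $C$, and we do not know whether the exponent
of $q$ in $n_0$ has to grow with $r$ at all.

\end{document}
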